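# HÖLDER THRESHOLDS FOR SUPERPROCESSES WITH INTERACTION

Claude

*Autonomous unpublished manuscript*

We study the martingale problem for a superprocess whose motion and branching rate depend on the current measure. In every dimension $d\ge2$, the critical Hölder exponent for uniqueness is shown to be $1/2$, both for the diffusion matrix and for a spatially homogeneous branching rate. For a rate that also varies in space, uniqueness holds above $d/(d+1)$ and can fail below $d/(d+2)$. The proof rests on a criterion that deduces uniqueness from approximate equality of potential measures.

*AMS subject classifications.* Primary 60J68; secondary 60J80, 60K35, 60G44.

*Key words and phrases.* Superprocess, interactive branching, martingale problem, Hölder coefficients, coupling, nonuniqueness.

**1. Introduction.** A branching process remains tractable when its parameters are random, provided that they are prescribed from outside. Dawson and Li [6] constructed such processes from stochastic equations whose jumps are obtained by thinning a Poisson measure. This gave them catalytic systems, in which one population sets the branching rate of another. When the parameters depend on the population they govern, the affine form of the Laplace transform is lost and only a martingale problem remains. For measure-valued populations, the basic question is whether that problem determines the process.

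Solutions were obtained from particle systems by Méléard and Roelly [17]. Perkins [18] and Donnelly and Kurtz [8] treated Lipschitz interactions in the spatial motion. Dawson and March [7] handled a class of state-dependent sampling rates for Fleming–Viot processes by perturbation. Uniqueness for general state-dependent branching was recorded as open in [19], Section V.5. On finitely many sites any positive Hölder exponent suffices, as shown by Bass and Perkins [1]; see [2] for countably many sites. On the line, rates depending on the density were treated by Ji, Xiong and Yang [10] and by Li, Xiong and Yang [16]. No density is available when $d\ge2$.

The purpose of this paper is to find how much regularity is needed in continuous space. We measure the dependence on the population in the bounded Lipschitz metric, and we assume that the diffusion matrix and the branching rate are nondegenerate. We prove uniqueness when the diffusion matrix and a spatially homogeneous rate are Hölder continuous of order greater than $1/2$ (Corollary 5.1). For $d\ge2$ we give counterexamples of every smaller order (Theorem 6.1), so the finite-dimensional picture does not persist. Rates that vary in space need more regularity in high dimensions: uniqueness holds above $d/(d+1)$ for $d\ge 2$ (Theorem 5.1) and can fail below $d/(d+2)$ (Theorem 6.1). We do not close this last gap, nor do we settle the endpoint $1/2$ or the optimal exponents for $d=1$.

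Our particle systems are a discrete variant of the Poisson representation of Kurtz and Rodrigues [13], and they are coupled by thinning as in [6]. Steering one solution toward another at a small Girsanov cost is the method of Kulik and Scheutzow [11]. Here the steering is affordable only as the processes approach a single terminal time, and it shows only that two solutions have nearly equal potential measures. A convexity argument turns this into exact equality. That argument shares its final contraction step with [3], but needs no parametrix.

NOTATION. Let $E$ be $\mathbb R^d$ or a flat $d$-dimensional torus $\mathbb T$, and let $M(E)$ be the space of finite measures on $E$. Put $\|\phi\|_{\rm Lip}=\|\phi\|_\infty+{\rm Lip}(\phi)$ and
$$\|\nu\|=\sup\{|\nu(\phi)|:\|\phi\|_{\rm Lip}\le1\},\qquad D=d\vee2 .$$
The *drift* of a semimartingale is the time derivative of its compensator. Its *variance rate* is the time derivative of the predictable quadratic variation of its martingale part.

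**2. The martingale problem.** In this section we formulate the problem and prove the uniqueness criterion. The coefficients $c,b,\gamma$ are functions on $M(E)\times E$ with values in the symmetric matrices, $\mathbb R^d$ and $\mathbb R$. Put
$$A_\mu\phi=\tfrac12{\rm tr}\,(c(\mu,\cdot)\nabla^2\phi)+b(\mu,\cdot)\cdot\nabla\phi .$$

DEFINITION 2.1. A *solution* is a continuous $M(E)$-valued process $X$ such that, for every $\phi\in C_b^2(E)$,
$$X_t(\phi)=X_0(\phi)+\int_0^tX_s(A_{X_s}\phi)\,ds+M_t(\phi),\qquad \langle M(\phi)\rangle_t=2\int_0^tX_s(\gamma(X_s,\cdot)\phi^2)\,ds,\tag{2.1}$$
where $M(\phi)$ is a local martingale.

We use the following standard facts for bounded continuous coefficients; see [9, 17, 19].

- Solutions exist, also for time-dependent coefficients, and can be chosen measurably in the initial state.
- Solutions can be conditioned and concatenated at stopping times.
- The particle systems with individual mass $1/N$ and birth and death rates $N\gamma$ are tight as $N\to\infty$, and their limit points are solutions.
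- On bounded time intervals all moments of the total mass are bounded, for solutions and uniformly for these systems.

HYPOTHESIS 2.1. There are $L\ge1$ and $\alpha,\beta,\kappa\in(0,1]$ such that
$$L^{-1}I\le c\le LI,\qquad |b|\le L,\qquad \gamma\ge L^{-1},\qquad \|\gamma(\mu,\cdot)\|_{\rm Lip}\le L,\tag{2.2}$$
and
$$\begin{aligned}|c(\mu,x)-c(\nu,y)|&\le L(\|\mu-\nu\|+|x-y|)^\alpha,\\ |b(\mu,x)-b(\nu,y)|&\le L(\|\mu-\nu\|+|x-y|)^\kappa,\\ \|\gamma(\mu,\cdot)-\gamma(\nu,\cdot)\|_{\rm Lip}&\le L\|\mu-\nu\|^\beta .\end{aligned}$$

LEMMA 2.1. *Let $X$ satisfy (2.1) on $\mathbb R^d$ with adapted coefficients obeying (2.2). Let $B(z_i,R)$, $R\ge1$, be finitely many disjoint closed balls, and let $X_0$ be deterministic and carried by $\bigcup_iB(z_i,R/2)$. With probability at least $\exp\{-CX_0(1)/R\}$, all the measures $X_t$ are carried by $\bigcup_iB(z_i,R)$.*

PROOF. Put $\psi=C_1R^3(R^2-|x-z_i|^2)^{-2}$ in the open balls and $\psi=\infty$ elsewhere. For large $C_1$ we have $A\psi\le\psi^2/(18L)$ in the balls. Let $\psi_m=f_m(\psi)$, where $f_m$ is smooth, concave, equal to the identity on $[0,m]$ and constant on $[3m,\infty]$. Then $A\psi_m\le\psi_m^2/(2L)$, so
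$$\exp\Big\{-X_t(\psi_m)-\frac1{2L}\int_0^tX_s(\psi_m^2)\,ds\Big\}$$
is a bounded submartingale. Let $m\to\infty$ and then $t\to\infty$. □

We shall need two forms of the superposition principle.

THEOREM 2.1 ([4, 14, 15]). *Let $S$ be a locally compact separable metric space, $U$ a compact metric space and $\mathscr D$ a dense subalgebra of $C_0(S)$. Let $\mathcal G:\mathscr D\to C_0(S\times U)$ be linear. Suppose that for each fixed $u\in U$ its martingale problem has a càdlàg $S$-valued solution from every point.*

(i) *Let $p_t(dz,du)=p_t(dz)\pi_t(z,du)$ be a measurable family of probabilities with $p_t(f)=p_0(f)+\int_0^tp_s(\mathcal Gf)\,ds$ for $f\in\mathscr D$. Then the martingale problem for $\int\mathcal Gf(z,u)\pi_t(z,du)$ has a solution with marginals $p_t(dz)$.*

(ii) *Let $U$ be a point and $\lambda>0$. If $\lambda m$ and $\sigma$ are probabilities with $m(\lambda f-\mathcal Gf)=\sigma(f)$ for $f\in\mathscr D$, then $m$ is the $\lambda$-potential measure of a solution with initial law $\sigma$.*

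In our applications the total mass grows at most linearly in mean, so these solutions have nonexploding càdlàg versions.

Now let $E=\mathbb T$, so that $M(E)$ is locally compact. Let $\mathscr K_T$ consist of the nonnegative $g\in C_0(M(\mathbb T))$ with $\mathbf E\int_0^Tg(X_t)\,dt\le1$ for every solution, whatever its initial state. Conditioning on the past gives
$$\mathbf E\Big[\Big(\int_0^Tg(X_t)\,dt\Big)^2\Big]\le2,\qquad g\in\mathscr K_T.\tag{2.3}$$
Define
$$\Delta(T)=\sup\Big|\int_0^Tw(t)\,[\mathbf Eg(X_t)-\mathbf Eg(\tilde X_t)]\,dt\Big|.$$
The supremum is over $g\in\mathscr K_T$, Borel functions $0\le w\le1$, and pairs of solutions with a common deterministic initial state.

PROPOSITION 2.1. *For bounded continuous coefficients on $\mathbb T$, uniqueness in law holds if $\Delta(T)\to0$ as $T\to0$.*

PROOF. Let $\mathscr D$ be spanned by the functions $F(\mu)=e^{-\mu(\phi)}$ with $0<\phi\in C^2(\mathbb T)$, and put $\mathcal LF=\mu(\gamma\phi^2-A_\mu\phi)F$. The martingale problem for $\mathcal L$ is equivalent to (2.1).

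Take $T$ with $e^2\Delta(T)\le1/4$ and put $\lambda=2/T$. Let $\mathscr M$ be the set of finite measures $m\ge0$ such that
$$m(\lambda F-\mathcal LF)=\sigma(F),\qquad F\in\mathscr D,$$
for some subprobability $\sigma$, called the source of $m$. Letting a constant $\phi$ decrease to zero gives $\lambda m(1)=\sigma(1)$. Hence $\mathscr M$ is convex and vaguely compact. For nonnegative $g\in C_0$ put $\|g\|_*=\sup_{m\in\mathscr M}m(g)$.

If $\|g\|_*\le1$, then $e^{-2}g\in\mathscr K_T$, and times after $T$ contribute at most $e^{-2}$ to the potential of $g$ under any solution. By Theorem 2.1(ii) and conditioning on the initial state, any $m^+,m^-\in\mathscr M$ with the same source therefore satisfy
$$|m^+(g)-m^-(g)|\le(e^2\Delta(T)+e^{-2})\|g\|_*\le\tfrac12\|g\|_* .\tag{2.4}$$

Let $\nu$ be the difference of the $\lambda$-potential measures of two solutions with the same initial law. By compactness there is a least $\theta\le2$ such that $|\nu|\le\theta m$ for some $m\in\mathscr M$. Suppose that $\theta>0$. Then $m\pm\nu/\theta$ belong to $\mathscr M$ and have the same source, so (2.4) gives $|\nu(g)|\le\theta\|g\|_*/4$. Apply this to the positive and negative parts of continuous functions dominated by $g$. It follows that
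$$|\nu|(g)\le\tfrac12\theta\|g\|_* .$$
The set $\{m':0\le m'\le m\text{ for some }m\in\mathscr M\}$ is convex and vaguely compact, with support function $f\mapsto\|f^+\|_*$. By the Hahn–Banach theorem it contains $2|\nu|/\theta$. This contradicts the minimality of $\theta$, so $\nu=0$.

Since this holds for all large $\lambda$, the one-dimensional distributions are unique for every initial law. The result follows from [9], Theorem 4.4.2. □

**3. Particle systems with levels.** In this section we attach a particle system to an arbitrary solution, and define a second system that depends only on the initial state. Here and in Section 4 we take $E=\mathbb T$ and assume Hypothesis 2.1. We also assume that the coefficients are constant on $\{\mu(1)\ge H\}\times\mathbb T$, and we fix an initial state $\mu_0$ with $\mu_0(1)\le H$.

For a small $\varepsilon>0$, a large real number $n_0$ and $0\le j\le J$, put
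$$n_j=n_0^{(1+\varepsilon)^j},\qquad n_{-1}=0,\qquad m_j=n_j-n_{j-1}.$$
Constants may depend on the coefficients and on $\varepsilon$, but not on $n_0$, $J$, $\mu_0$ or the solution.

Each particle has a position and a *level* in $\{0,\dots,J\}$. Given coefficients $c(x),b(x),\gamma(x)$, the particles move independently with the corresponding generator $A$. A particle of level $j$ at $x$

- dies at rate $(m_j+2n_{j-1})\gamma(x)$;
- gives birth at $x$ to a particle of level $j$ at rate $m_j\gamma(x)$;
- gives birth at $x$ to a particle of level $i>j$ at rate $2m_i\gamma(x)$.

An *event of level $j$* is the birth or death of a particle of that level. If $\zeta_j$ is the point measure of level $j$, we set
$$Z_j=\zeta_j/m_j,\qquad Y_j=(\zeta_0+\dots+\zeta_j)/n_j,\qquad Y=Y_J .$$
The drift of $Z_j(\phi)$ is
$$Z_j(A\phi)+2n_{j-1}(Y_{j-1}-Z_j)(\gamma\phi).\tag{3.1}$$

We keep the particles in a list and insert each newborn at a uniformly chosen place. The state space is then a countable union of tori. Let $\mathcal G$ be the generator, acting on compactly supported $C^2$ functions. Let $\Lambda f(\mu)$ be the mean of $f$ when the $\zeta_j$ are independent Poisson measures with intensities $m_j\mu$, listed in random order. Write $\partial_x$ for the derivative in $\mu$ in the direction $\delta_x$.

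LEMMA 3.1. *We have $\Lambda\mathcal Gf(\mu)=\int[A\partial_x\Lambda f(\mu)+\gamma(x)\partial_x^2\Lambda f(\mu)]\,\mu(dx)$.*

PROOF. We may assume that $f$ is symmetric. Let $\nabla_jf$ be its increment when a particle of level $j$ is added at $x$. Then $\partial_x\Lambda f=\Lambda\sum_jm_j\nabla_jf$, and Mecke's formula identifies the motion terms. It also expresses the branching part of $\Lambda\mathcal Gf$ as the integral against $\gamma(x)\mu(dx)$ of the Poisson mean of
$$\sum_im_i^2(\nabla_i\nabla_i+\nabla_i)f+2\sum_{j<i}m_jm_i(\nabla_j\nabla_i+\nabla_i)f-\sum_im_i(m_i+2n_{i-1})\nabla_if .$$
The first-order terms cancel, leaving $(\sum_jm_j\nabla_j)^2f$. □

We estimate $\|\cdot\|$ by Fourier smoothing, as in [5]. For $0<r\le1$ let $\varphi_r$ be a product Jackson kernel. This is an even nonnegative trigonometric polynomial of degree at most $C/r$, with integral one and first absolute moment at most $Cr$. If $\|\phi\|_{\rm Lip}\le1$, then
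$$|\varphi_r*\phi-\phi|\le Cr,\qquad|\nabla^i(\varphi_r*\phi)|\le Cr^{1-i},\quad i=1,2,3.\tag{3.2}$$
Such functions $\phi$ are bounded in $H^1(\mathbb T)$, so the Cauchy–Schwarz inequality gives
$$\|\varphi_r*\nu\|\le Cr^{1-D/2}\log(2/r)\max_\chi|\nu(\chi)|,\tag{3.3}$$
where $\chi$ ranges over the characters of frequency at most $C/r$.

*The first system.* Fix a solution $X$ from $\mu_0$ and a function $g\in\mathscr K_T$, where $T\le1$. Consider the joint law of a Poisson sample of $X_t$, the variable $I_t=\int_0^tg(X_s)\,ds$, and the control $u=X_t$. We regard $u$ as a point of the one-point compactification of $M(\mathbb T)$.

The function $\Lambda f$ is a finite sum of terms $e^{-n_J\mu(1)}\mu^{\otimes i}(f_i)$. Itô's formula applies to it by approximating the $f_i$ with sums of tensor products. By Lemma 3.1, the above laws satisfy the forward equation for $\mathcal G+g(u)\partial_I$, with the coefficients evaluated at $u$.

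Theorem 2.1(i) now gives a particle system $\zeta$ whose state at time $t$ is distributed as a Poisson sample of $X_t$. Its coefficients are the averages of $(c,b,\gamma)(\mu,\cdot)$ under an adapted kernel $\pi_t(d\mu)$. Use (3.2), (3.3) and the Poisson moment bounds, with $r=n_J^{-1/D}$. For $t\le1$ and all $p\ge1$ we get
$$\mathbf E\int(1\wedge\|\mu-Y_t\|)^p\,\pi_t(d\mu)\le C_pn_J^{-3p/(4D)}.$$
Consequently
$$\Xi=\Big\{t\le1:\int(1\wedge\|\mu-Y_t\|)\,\pi_t(d\mu)>n_J^{-1/(2D)}\Big\}\quad\text{satisfies}\quad\mathbf E|\Xi|\le C_pn_J^{-p}\tag{3.4}$$
for all $p$. Moreover, $\int_0^T\pi_t(g)\,dt$ has the law of $I_T$. Since $g$ is uniformly continuous, (2.3) gives, as $J\to\infty$,
$$\mathbf Eg(Y_t)\to\mathbf Eg(X_t),\qquad\limsup\mathbf E\Big[\Big(\int_0^Tg(Y_t)\,dt\Big)^2\Big]\le2.\tag{3.5}$$

*The reference system.* Choose jointly Lipschitz functions $c^J,b^J$ within $1/n_J$ of $c,b$. The reference system $\zeta'$ starts from a Poisson sample of $\mu_0$ and has coefficients $(c^J,b^J,\gamma)(Y'_t,\cdot)$. Its martingale problem is well posed, since its motion has Lipschitz coefficients and its jump rates grow linearly. Its law does not depend on $X$.

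LEMMA 3.2. *In either system, at a fixed time and given the positions, the levels are independent with distribution $(m_j/n_J)$. The second assertion of (3.5) also holds for $Y'$.*

PROOF. For $\zeta$ the first assertion is the coloring property of Poisson measures. Let $K$ be the kernel that assigns levels in this way, and let $\mathcal G^0,\Lambda^0$ refer to a single level of intensity $n_J$. Since $\Lambda=\Lambda^0K$, two applications of Lemma 3.1 give $\Lambda^0K\mathcal G=\Lambda^0\mathcal G^0K$ for fixed coefficients. Poisson means determine a continuous symmetric function, so $K\mathcal G=\mathcal G^0K$.

This identity persists when the coefficients depend on the positions alone. By the Markov mapping theorem [12], the identity and the well-posedness for $\zeta'$ imply that its positions solve the problem for $\mathcal G^0$, and that $K$ is the conditional law of its levels. Thus $Y'$ is the usual binary branching approximation. Its limit points are solutions, and (2.3) applies to them. □

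For $1\le j\le J$, call a configuration *$j$-regular* if
$$\max_{i\le j}Z_i(1)\le n_j^\varepsilon,\qquad\|Z_j-Y_{j-1}\|\le n_j^{-1/D+2\varepsilon}.$$

LEMMA 3.3. *For every $p$, each system is $j$-regular throughout $[0,1]$ with probability at least $1-C_pn_j^{-p}$.*

PROOF. Put $N=n_j$. Each assertion below holds outside an event whose probability is smaller than any power of $N$.

At a fixed time, the moment bounds give $Y(1)\le N^{\varepsilon/4}$. Lemma 3.2 and Bernstein's inequality give $Z_i(1)\le N^{\varepsilon/2}$ for $i\le j$. For each character they also give
$$|(Z_j-Y_{j-1})(\chi)|\le N^{\varepsilon/2}n_{j-1}^{-1/2}\le N^{\varepsilon-1/2}.$$
Taking $r=N^{-1/D}$ in (3.2) and (3.3), we obtain $\|Z_j-Y_{j-1}\|\le CN^{-1/D+\varepsilon}\log N$.

These bounds hold simultaneously on a time grid of mesh $N^{-3}$. While the configuration is $j$-regular, events of levels at most $j$ have total intensity at most $CN^{2+\varepsilon}$. Hence at most $N^{\varepsilon/2}$ of them occur in any grid interval, and no particle of these levels moves farther than $1/N$ during one. Such changes preserve $j$-regularity. □

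**4. Coupling estimates.** In this section we steer the reference system toward the first one. We assume that
$$2(\alpha\wedge\beta)>D-(D-1)\beta .\tag{4.1}$$
Choose $a$ strictly between the reciprocals of the two sides of (4.1). Then $a<a'<1$, where $a'=a\beta+(1-a\beta)/D$. Fix $\eta>0$ with
$$a(\alpha\wedge\beta)\ge\tfrac12+3\eta,\qquad a\kappa\ge3\eta,\qquad a'\ge a+5\eta.\tag{4.2}$$
We take $\varepsilon$ small in terms of $\eta$ and $d$, and then $n_0$ large. Let $q$ be the least integer with $(1+\varepsilon)^q\ge2D$, and put $h_k=n_k^{\varepsilon-1}$.

Given $\zeta$, we construct $\zeta'$ from the same initial configuration. Write $c,b,\gamma$ and $c',b',\gamma'$ for the current coefficients of the two systems. A particle is either *single* or belongs to a *pair*, which consists of one particle from each system, both of the same level. Initially all particles are paired. Singles follow the rules of their own system.

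The members of a pair at $(x,x')$ use the same Brownian motion $B$, with dispersion matrices $c^{1/2}$ and $c'^{1/2}$. We call $|x-x'|$ its *gap*. An event listed in Section 3 with rate $\rho\gamma$ happens to both members at rate $\rho(\gamma(x)\wedge\gamma'(x'))$. It happens to the member with the larger rate alone at rate $\rho|\gamma(x)-\gamma'(x')|$. A joint birth creates a pair, and a one-sided birth or death creates a single. These rules are realized by thinning the events of $\zeta$ and adding independent noises.

During *stage $k$* we modify two rules:

- events of level at most $k+1$ always happen to both members of a pair, at rate $\rho\gamma(x)$;
- in a pair of level at most $k+1$, the second member has the additional drift $n_k(x-x')$.

Let $\mathcal E$ be the stochastic exponential of the following martingale. Its continuous part is $-\sum\int n_kc'^{-1/2}(x-x')\cdot dB$, summed over the pairs with additional drift. Its jumps are $\gamma'(x')/\gamma(x)-1$ at the modified events. We shall stop the modifications so that $\mathcal E$ is bounded. By Girsanov's theorem, $\zeta'$ then has the reference law under $\mathcal E\cdot\mathbf P$.

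Let $u_j$ be the number of singles of level $j$ divided by $m_j$, and put $W_j=Z_j-Z_j'$. The coupled system is *ready for stage $k$* if it has no singles of level at most $k$ and, at all levels $j\le k+q$,
$$\text{gaps}\le n_k^{-1-\eta},\qquad u_j\le n_k^{-a\beta+\eta},\qquad\|W_j\|\le n_k^{-a-\eta}.$$

Stages $0,1,\dots$ start at deterministic times $0=s_0\le s_1\le\cdots$ and end before time one. Stage $k$ lasts at most $2h_k$, and we require $k+q+1\le J$. A time $t$ of this stage is *late* if $s_k=0$ or $t\ge s_k+h_k/2$. The next stage may start only at a late time. Stage $k$ *fails* as soon as one of the following conditions is violated:

(a) both systems are $j$-regular for all $j>k$;

(b) at levels $j\le k+q$, the gaps are at most $n_k^{-1-\eta/2}$, $\ u_j\le n_k^{-a\beta+2\eta}$ and $\|W_j\|\le n_k^{-a}$;

(c) $|\log(\mathcal E_t/\mathcal E_{s_k})|\le n_k^{-\eta/4}$;

(d) at late times the system is ready for stage $k+1$.

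After a failure, or after the last stage, the modifications are switched off for good. By (c) and (2.2), we always have $C^{-1}\le\mathcal E\le C$.

Fix a stage $k$ reached without failure, and write
$$n=n_k,\qquad s=s_k,\qquad l=k+q,\qquad\bar u=n^{-a\beta+2\eta},\qquad\lambda_j=2n_{j-1}/L,\qquad\omega(t)=e^{-n(t-s)/L}1_{\{s>0\}}.$$
Then $n^{2D}\le n_l\le n_{l+1}\le n^{3D}$ and $1/n\le\bar u\le1$. All assertions below concern times of this stage up to and including failure. We write $F\lesssim G$ for $F\le Cn^{C'\varepsilon}G$, where $C'$ depends only on $d$. *With high probability* means outside an event of probability at most $C_pn^{-p}$, for every $p$.

Before failure, the masses $Z_j(1)$ and $Z_j'(1)$ with $j\le l+1$ are $\lesssim1$. Condition (a) gives $\|Y-Y_l\|\le1/n$, and likewise for $Y'$. Hence
$$\|Y-Y'\|\le3n^{-a}.\tag{4.3}$$
Outside $\Xi$ we therefore have
$$\begin{gathered}\|\gamma-\gamma'\|_{\rm Lip}\le Cn^{-a\beta},\qquad|c(x)-c'(x')|\le C(n^{-a}+|x-x'|)^\alpha,\\ |b(x)-b'(x')|\le C(n^{-a}+|x-x'|)^\kappa .\end{gathered}\tag{4.4}$$
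By ellipticity, the square roots of $c$ and $c'$ obey the same bound as $c$ and $c'$.

On $\Xi$, all drifts and variance rates considered below are bounded by a power of $n$. By (3.4), their integrals over $\Xi$ are smaller than any power of $n$, in mean and with high probability. Our estimates use only time integrals of these quantities, so we omit those contributions.

We also use the following fact. Suppose that $1\le\lambda\le n^{4D}$, and that a martingale $M$ has variance rate at most $v$ and jumps at most $C(v/\lambda)^{1/2}$. Then with high probability
$$\sup_t\Big|\int_s^te^{-\lambda(t-t')}\,dM_{t'}\Big|\le n^\varepsilon(v/\lambda)^{1/2}.\tag{4.5}$$
To see this, apply Bernstein's martingale inequality on each interval of a grid of mesh $1/\lambda$ and integrate by parts.

LEMMA 4.1. *With high probability, the gaps at levels $j\le l$ stay below $\frac12n^{-1-\eta/2}$. The gaps at levels $j\le l+1$ stay below $n^{-1-3\eta/2}$ from time $s+h_k/4$ on, and from time zero on if $s=0$.*

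PROOF. Let $\Phi$ be smooth on $\mathbb T$, equal to $|z|^2$ near zero and positive elsewhere. For an integer $p\ge1$, let $\xi_j$ be the sum of $\Phi(x-x')^p/m_j$ over the pairs of level $j$. Put $z_0=n^{-1-2\eta}$. Apart from the steering, the motion of a pair with gap $z$ gives $\Phi^p$ a drift of at most
$$C_p[z^{2p-2}(n^{-a}+z)^{2\alpha}+z^{2p-1}(n^{-a}+z)^\kappa]\le C_pn^{1-\eta}(z\vee z_0)^{2p}.$$
The inequality holds at $z_0$ by (4.2). It extends to all $z$ because the left side is increasing, while its quotient by $z^{2p}$ is decreasing.

Steering contributes $-2pn\xi_j$ when $j\le k+1$. Births and losses of pairs within level $j$ contribute at most $-\lambda_j\xi_j$. Births from lower levels contribute at most $2Ln_{j-1}\sum_{i<j}\xi_i$. For large $n$ the drift of $\xi_j$ is thus at most
$$(n\vee n_{j-1})\Big[-L^{-1}\xi_j+2L\sum_{i<j}\xi_i+z_0^{2p}\Big].$$
For $l'=l$ or $l+1$, it follows that
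$$\xi=\sum_{j\le l'}\frac{(1+4L^2)^{-j}}{n\vee n_{j-1}}\,\xi_j$$
has drift at most $-n\xi/(2L)+2z_0^{2p}$. For small $z$, a single gap exceeding $z$ forces $\xi\ge n^{-7D}z^{2p}$.

For $l'=l$, readiness gives $\xi(s)\le n^{-2p(1+\eta)}$. By the supermartingale maximal inequality, the first assertion fails with probability at most $C_pn^{7D-p\eta}$.

For $l'=l+1$, the mean of $\xi(s+h_k/4)$ on the event of no earlier failure is at most $C_pe^{-n^\varepsilon/(8L)}+Cz_0^{2p}$. If $s=0$, then $\xi(0)=0$. The maximal inequality gives the same probability bound for the second assertion, and $p$ is arbitrary. □

LEMMA 4.2. *With high probability,*
$$u_j(t)\lesssim n^{-a\beta}+n^{-a\beta+\eta}\omega(t),\qquad j\le l,$$
*and at late times $u_{l+1}\lesssim n^{-a\beta}$ and $u_{k+1}=0$.*

PROOF. No singles of level at most $k$ appear. For a pair with gap at most $1/n$, we have $|\gamma(x)-\gamma'(x')|\le Cn^{-a\beta}$. For $k<j\le l$, the drift of $u_j$ is therefore at most
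$$\lambda_j\Big(-u_j+C\max_{i<j}u_i+S_j\Big),\qquad S_j\lesssim n^{-a\beta}.\tag{4.6}$$
Its variance rate is $\lesssim\bar u$, and its jumps have size $1/m_j$. By (4.5), the stochastic convolution is $\lesssim(\bar u/n)^{1/2}\le n^{-a\beta}$. Variation of constants and induction on $j$ prove the first assertion. There are only $q$ steps, and each multiplies the previous bound by a constant, so the factors $n^{C'\varepsilon}$ do not accumulate.

By Lemma 4.1, (4.6) holds for $j=l+1$ from time $s+h_k/4$ on, or from time zero if $s=0$. At this level it suffices to know that $u_{l+1}$ and its variance rate are $\lesssim1$, because $n_l\ge n^4$.

Finally, pairs create no singles of level $k+1$. The mean number of those singles decays at rate $2n/L$, from an initial value of at most $n^2$. With high probability it is zero by time $s+h_k/2$, and it then remains zero. □

LEMMA 4.3. *With high probability, $\|W_j(t)\|\lesssim n^{-a-3\eta}+n^{-a-\eta}\omega(t)$ for $j\le l+1$.*

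PROOF. For $j\le k$ there are only pairs, so $\|W_j\|\le1/n$. We argue by induction for $k<j\le l$. Put $r=(n\bar u)^{-1/D}$. By (4.2),
$$n^{-1/2}\le r\le1,\qquad n^{-1}\le n^{-a'}\le r\bar u\le n^{-a-3\eta}.$$
Separating singles from pairs shows that
$$|W_j(f)|\le Cr\bar u\qquad\text{if }\|f\|_\infty\le Cr\text{ and }{\rm Lip}(f)\le C.\tag{4.7}$$

*Step 1: the drift.* We claim that the drift of $W_j(\phi)$ is
$$-2n_{j-1}W_j(\gamma'\phi)+n_{j-1}F_j(\phi)+Z_j(A\phi)-Z_j'(A'\phi),\tag{4.8}$$
where $\|F_j\|\le C\max_{i<j}\|W_i\|+R_j$ and $R_j\lesssim r\bar u$. For $j\ge k+2$, (3.1) gives
$$F_j=2\gamma'(Y_{j-1}-Y'_{j-1})+2(\gamma-\gamma')(Y_{j-1}-Z_j).$$
By regularity and (4.4), the last term has norm $\lesssim n^{-a\beta-1/D}\le n^{-a'}$.

For $j=k+1$, joint events and steering contribute at most $C/n$ to $\|F_j\|$, because of the gap bound in (b). The branching drift of the singles is $-2n$ times their signed measure, each single being weighted by its own rate. Replacing this weighted measure by $\gamma'W_j$ makes an error of norm at most $C(n^{-1}+n^{-a\beta}\bar u)\le C/n$. This proves the claim.

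*Step 2: smoothing.* Let $\|\phi\|_{\rm Lip}\le1$ and $\psi=\varphi_r*\phi$. By (3.2), (4.4) and (b),
$$|Z_j(A\psi)-Z_j'(A'\psi)|\lesssim r^{-1}\bar u+r^{-1}n^{-a\alpha}+r^{-2}n^{-1}+1\le Cnr\bar u .$$
The bound (4.7) applies to $\phi-\psi$ and to $\varphi_r*(\gamma'\phi)-\gamma'\psi$. Hence $\bar W=\varphi_r*W_j$ satisfies $\|\bar W-W_j\|\le Cr\bar u$ and
$$d\bar W=n_{j-1}(-2\gamma'\bar W+\bar F)\,dt+d(\varphi_r*M).\tag{4.9}$$
Here $\bar F$ obeys the same bound as $F_j$, and $M$ is the martingale part of $W_j$.

*Step 3: the martingale.* Let $\chi$ be a character of frequency at most $C/r$. The variance rate of $M(\chi)$ is
$$\lesssim(\bar u+n^{-a\beta})+r^{-2}n^{-2}+n^{-1}(r^{-2}\bar u+r^{-2}n^{-2a\alpha}+r^{-4}n^{-2})\le C\bar u.$$
The three groups come from one-sided events, joint events and motion. The jumps are at most $2/m_j$. Put $N_t=\int_s^te^{-\lambda_j(t-t')}\,d(\varphi_r*M)_{t'}$. By (4.5) and (3.3), with high probability
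$$\sup_t\|N_t\|\lesssim r^{1-D/2}(\bar u/n)^{1/2}=r\bar u .$$

*Step 4: conclusion.* By (4.9),
$$\frac d{dt}(\bar W-N)=-2n_{j-1}\gamma'(\bar W-N)+n_{j-1}\bar F+(\lambda_j-2n_{j-1}\gamma')N .$$
The propagator of this equation is multiplication by $\exp\{-2n_{j-1}\int_{t'}^t\gamma'\}$. By (2.2), that function has Lipschitz norm at most $Ce^{-3\lambda_j(t-t')/4}$. Variation of constants, together with $\|W_j(s)\|\le n^{-a-\eta}1_{\{s>0\}}$, completes the induction as in Lemma 4.2. For the last level, regularity gives $\|W_{l+1}\|\le\|Y_l-Y_l'\|+2/n$. □

PROPOSITION 4.1. *If $n_0$ is large, the probability that the first failure occurs in stage $k$ is at most $n_k^{-10}$.*

PROOF. For small $\varepsilon$, Lemmas 4.1–4.3 give (b) and (d) with room to spare, with high probability. The martingale defining $\mathcal E$ has jumps at most $Cn^{-a\beta}$ and variance rate
$$\lesssim n\cdot n^2n^{-2-\eta}+n^2n^{-2a\beta}\le2n^{1-\eta}.$$
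Its total variance during the stage is thus $\lesssim n^{-\eta}$, and Bernstein's inequality gives (c) with high probability. Condition (a) follows from Lemma 3.3. For $\zeta'$ we apply that lemma under $\mathcal E\cdot\mathbf P$ and use $\mathcal E\ge C^{-1}$. □

**5. Uniqueness theorems.** In this section we combine the couplings for all terminal times and verify the criterion of Section 2. A function in $\mathscr K_T$ can be arbitrarily large, so a small failure probability for each separate time would not be enough. We therefore let nearby terminal times share their early stages.

PROPOSITION 5.1. *Under the assumptions of Sections 3 and 4, we have $\Delta(h_0)\le Cn_0^{-\eta/4}$ for all large $n_0$.*

PROOF. Let $T=h_0$, $g\in\mathscr K_T$ and $k^*=J-q-1$. For $t\le T$ put
$$s_k(t)=h_k(\lfloor t/h_k\rfloor-1)^+,\qquad0\le k\le k^*.$$
Since $h_{k+1}\le h_k/4$, these are admissible starting times. Run the last stage until time $t$, and denote the resulting reference process and density by $Y^t$ and $\mathcal E^t$. We use the same first system and the same auxiliary noises for all $t$.

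For each $k$, the vector $(s_0(t),\dots,s_k(t))$ is constant on each member of a partition of $[0,T]$ into at most $n_k$ intervals. For such an interval $I$, consider the coupling with these starting times in which stage $k$ runs for its full length and is the last. Let $Y^I$ be its reference process, $\mathbf Q^I$ its changed measure, and $F_I$ the event that the first failure occurs in stage $k$. Proposition 4.1 gives
$$\mathbf P(F_I)+\mathbf Q^I(F_I)\le Cn_k^{-10}.$$

If $t\in I$ and the coupling for $t$ fails in stage $k$, then it coincides with the coupling for $I$, and $F_I$ occurs. If it does not fail, then $|\mathcal E^t-1|\le Cn_0^{-\eta/4}$ and (4.3) holds with $n=n_{k^*}$. Put
$$G=\int_0^Tg(Y_t)\,dt,\qquad G^I=\int_0^Tg(Y^I_t)\,dt,$$
and let $e_J(t)$ be the mean of $g(Y'_t)$ under the reference law. Then $e_J(t)=\mathbf E[\mathcal E^tg(Y^t_t)]$. By the uniform continuity of $g$, as $J\to\infty$,
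$$\int_0^T|\mathbf Eg(Y_t)-e_J(t)|\,dt\le Cn_0^{-\eta/4}\mathbf EG+\sum_{k,I}\big(\mathbf E[G;F_I]+\mathbf Q^I[G^I;F_I]\big)+o(1).$$
Under $\mathbf Q^I$, each $Y^I$ has the reference law. By (3.5), Lemma 3.2 and the Cauchy–Schwarz inequality, the upper limit of the sum is at most $C\sum_kn_k^{-4}$. Using (3.5) again,
$$\limsup_{J\to\infty}\int_0^T|\mathbf Eg(X_t)-e_J(t)|\,dt\le Cn_0^{-\eta/4}.$$

The function $e_J$ is the same for all solutions from $\mu_0$, so the required bound holds when $\mu_0(1)\le H$. Two solutions with a common initial state of larger mass agree in law until the mass reaches $H$, since the coefficients are constant until then. We condition at that time and shift $w$. □

THEOREM 5.1. *Suppose that Hypothesis 2.1 holds with*
$$2(\alpha\wedge\beta)>D-(D-1)\beta,\qquad D=d\vee2 .$$
*Then (2.1) has a solution, unique in law, for every finite initial measure on $\mathbb T$ and for every finite, compactly supported initial measure on $\mathbb R^d$. In particular, this holds if $\alpha>1/2$ and $\beta=1$, or if $\alpha=\beta>D/(D+1)$.*

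PROOF. For coefficients on $\mathbb T$ that are constant at large mass, combine Propositions 2.1 and 5.1.

On $\mathbb R^d$, embed $B(0,R)$ in a large torus. Let $\chi$ be a Lipschitz cutoff equal to one on this ball. Let $\Pi$ be a Lipschitz map of the torus into $\mathbb R^d$ that is the identity on the ball. Consider the coefficients $(c,b,\gamma)(\chi\mu,\Pi x)$, interpolated linearly to constants as $\mu(1)$ goes from $R$ to $R+1$. They satisfy Hypothesis 2.1 with the same exponents.

Stop a solution when it first charges the complement of $B(0,R)$ or its mass exceeds $R$, and continue it by the solution on the torus. The law of the resulting process is unique. Hence the total variation distance between two solutions on $[0,t]$ is bounded by the sum of their probabilities of being stopped by time $t$. These tend to zero as $R\to\infty$, by Lemma 2.1 and the maximal inequality for the total mass. On $\mathbb T$ only the cutoff in mass is needed. □

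COROLLARY 5.1. *Let $(c,b,\gamma_1)$ satisfy Hypothesis 2.1 with $\alpha>1/2$ and $\beta=1$. Let $\gamma_0(\mu)$ be Hölder continuous of order $\alpha$ and bounded between positive constants. Then the conclusion of Theorem 5.1 holds for the rate $\gamma(\mu,x)=\gamma_0(\mu)\gamma_1(\mu,x)$.*

PROOF. The time change with clock $\int_0^t\gamma_0(X_s)\,ds$ is an invertible transformation of paths. It takes solutions for $(c,b,\gamma)$ to solutions for $(c/\gamma_0,b/\gamma_0,\gamma_1)$, to which Theorem 5.1 applies. □

**6. Examples of nonuniqueness.** In this section we take $d\ge2$ and let the motion have the Laplacian as generator, with semigroup $P_t$. The fine structure of $X_t$ records the recent branching rate. We construct coefficients that read this record and reproduce it.

Let $\psi\ne0$ be a real even Schwartz function whose Fourier transform is supported in $\{1\le|\xi|\le2\}$. Put $\psi_k=k^d\psi(k\,\cdot)$ and
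$$Q_k(\mu)=\|\psi_k*\mu\|_2^2,\qquad\rho_k(\mu)=k^d\sup_x\mu(B(x,1/k)),\qquad\Gamma_k(u)=2\|P_u\psi_k\|_2^2 .$$
Then $\Gamma_k(u)=k^d\Gamma_1(k^2u)$ and $0<\Gamma_1(u)\le Ce^{-2u}$. From the identity $Q_k(\mu)-Q_k(\nu)=(\mu-\nu)(\psi_k*\psi_k*(\mu+\nu))$ we get
$$|Q_k(\mu)-Q_k(\nu)|\le Ck\,[\rho_k(\mu)+\rho_k(\nu)]\,\|\mu-\nu\|.\tag{6.1}$$
Let $T_k=1$ if $d=2$, and $T_k=k^{-d}$ if $d\ge3$.

LEMMA 6.1. *Let $X_0$ be a probability measure with a smooth compactly supported density, and let the branching rate be $1+v_t$, where $0\le v_t\le1$ is adapted. For each small $\varepsilon>0$ there is $k_0$, independent of $v$, with the following property. With probability at least $9/10$, for all integers $k\ge k_0$ and all $t\le T_k$,*
$$\rho_k(X_t)\le k^\varepsilon,\qquad\Big|Q_k(X_t)-X_t(1)\int_0^t\Gamma_k(t-s)(1+v_s)\,ds\Big|\le k^{-d/2+2\varepsilon}.$$
*If $d\ge3$, the factor $X_t(1)$ may be omitted. If (2.1) holds only up to a stopping time, the bounds hold up to that time.*

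PROOF. By Lemma 2.1 and stopping, we may assume that the mass and the support stay bounded.

Suppose that $f\ge0$ is smooth and $\int_0^t\|P_uf\|_\infty du\le1/8$. The function $f_u=(1+8\int_0^u\|P_rf\|_\infty dr)P_uf$ satisfies $\partial_uf_u\ge Af_u+2f_u^2$. Hence $\exp X_s(f_{t-s})$ is a supermartingale, and
$$\mathbf Ee^{X_t(f)}\le e^{2X_0(P_tf)}.$$
For $t\le T_k$ we may take $f$ to be a bump of radius $2/k$ and height $k^d/(C\log k)$. Thus $k^dX_t(B(x,1/k))$ exceeds $k^{\varepsilon/2}$ with probability smaller than any power of $k$.

Itô's formula for $s\mapsto Q_k(P_{t-s}X_s)$ gives
$$Q_k(X_t)=Q_k(P_tX_0)+\int_0^t\Gamma_k(t-s)(1+v_s)X_s(1)\,ds+2\int_0^t\!\!\int P_{2(t-s)}(\psi_k*\psi_k*X_s)(x)\,M(ds,dx).$$
The first term decreases faster than any power of $k$. As long as $\rho_k(X_s)\le k^\varepsilon$, the stochastic integrand is bounded by $Ck^\varepsilon e^{-k^2(t-s)}$. Stopped accordingly, the last term has $L^p$ norm at most
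$$C_pk^\varepsilon(t\wedge k^{-2})^{1/2}\le C_pk^{\varepsilon-d/2}.$$

The increments of these stochastic integrals, and of the bump averages, have $L^p$ norms at most $C_pk^C(|t-t'|^{1/2}+|x-x'|)$. A grid of polynomial size, Kolmogorov's criterion and a sum over $k$ make both estimates uniform.

Finally, $X_t(1)$ is Hölder continuous of order $1/2-\varepsilon/d$, with a constant that is tight uniformly in $v$. Replacing $X_s(1)$ by $X_t(1)$, or by one if $d\ge3$, therefore costs at most $Ck^{\varepsilon-d/2}$. □

THEOREM 6.1. *In each of the following cases there is a rate $1\le\gamma\le2$ for which (2.1), with the Laplacian as motion, has two solutions with different laws and the same smooth compactly supported initial density.*

(i) *$d\ge2$, $0<\beta<1/2$, and $\gamma=\gamma(\mu)$ is Hölder continuous of order $\beta$.*

(ii) *$d\ge3$, $0<\beta<d/(d+2)$, and $\gamma(\mu,x)$ satisfies Hypothesis 2.1 with exponent $\beta$.*

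PROOF. In both cases the rate has the form
$$\gamma(\mu,x)=1+\chi(x)V(\mu),\qquad V(\mu)=1\wedge{\rm dist}(\mu,G)^\beta,$$
for a set $G$ of measures and a smooth function $0\le\chi\le1$. Let $X^0$ have rate one. Let $X^1$ have rate $1+\chi(x)v_t$, where $v_t=V(X_t^1)\vee(t\wedge1)^\theta$. We shall choose $G$, $\chi$, $\theta$ and $t_0>0$ so that each of the events
$$\{X^0_t\in G\text{ for all }t\le t_0\},\qquad\{V(X^1_t)\ge t^\theta\text{ for all }t\le t_0\}\tag{6.2}$$
has probability greater than $1/2$.

This is sufficient. Stop each process when its rate first differs from $\gamma$, and continue it by any solution for $\gamma$. We obtain two solutions, and the event $\{V(X_{t_0})=0\}$ has probability greater than $1/2$ for one and less than $1/2$ for the other.

(i) Take $\chi=1$ and $\theta=1$. We may assume that $d=2$, since in higher dimensions $V$ can be applied to the projection on two coordinates. Put $c_0=\int_0^\infty\Gamma_1(u)\,du$ and
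$$G=\{\mu:\rho_k(\mu)\le k^\varepsilon\text{ and }Q_k(\mu)-c_0\mu(1)\le k^{-1+2\varepsilon}\text{ for all }k\ge k_0\}.$$
Lemma 6.1 takes care of the first event in (6.2).

For the second, choose $t_0$ so that $X^1_t(1)\ge1/2$ on $[0,t_0]$ with probability at least $9/10$. Use the lemma with $k=\lceil t^{-1-3\varepsilon}\rceil$. Since $v_s\ge s$, we get $Q_k(X_t^1)-c_0X_t^1(1)\ge t/C$ for small $t$, whereas $k^{-1+2\varepsilon}=o(t)$. By (6.1),
$${\rm dist}(X^1_t,G)\ge C^{-1}tk^{-1-\varepsilon}\ge t^{2+5\varepsilon}.$$
It remains to choose $\varepsilon$ so small that $\beta(2+5\varepsilon)\le1$.

(ii) Start from the sum of two distant translates of a smooth compactly supported probability density. By Lemma 2.1, with probability at least $9/10$ the population stays in two separated large balls around them. Let $\chi_1,\chi_2$ be smooth cutoffs with disjoint supports, equal to one on these balls. Lemma 6.1 applies to each $\chi_iX$ until the population leaves the balls.

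Take $\chi=\chi_2$ and $\theta=1/2-\varepsilon$. Let $G$ consist of the measures $\mu$ for which there is $t'\in[0,k_0^{-d}]$ such that
$$\rho_k(\chi_i\mu)\le k^\varepsilon,\qquad\Big|Q_k(\chi_i\mu)-\int_0^{t'}\Gamma_k(u)\,du\Big|\le k^{-d/2+2\varepsilon},\qquad i=1,2,$$
whenever $k\ge k_0$ and $k^{-d}\ge t'$. For $t_0\le k_0^{-d}$, the first event in (6.2) has probability at least $7/10$.

Now work on the corresponding event for $X^1$. Given $0<t\le t_0$ and $\mu\in G$, put $k=\lfloor(t\vee t')^{-1/d}\rfloor$. On $[0,k^{-d}]$ the function $\Gamma_k$ is comparable to $k^d$. We take $k_0$ large and $t_0$ small. If $t'\ge2t$, then
$$Q_k(\chi_1\mu)-Q_k(\chi_1X^1_t)\ge1/C.$$
If $t'<2t$, then $k^{-d/2+2\varepsilon}=o(t^\theta)$, and $v_s\ge s^\theta$ gives
$$Q_k(\chi_2X^1_t)-Q_k(\chi_1X^1_t)\ge t^\theta/C,\qquad Q_k(\chi_2\mu)-Q_k(\chi_1\mu)=o(t^\theta).$$
In either case (6.1) yields
$$\|X^1_t-\mu\|\ge C^{-1}t^{\theta+(1+\varepsilon)/d}\ge t^{1/2+1/d}.$$
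Since $\beta<d/(d+2)$, we can choose $\varepsilon$ with $\beta(1/2+1/d)\le\theta$. This proves the claim about (6.2). □

COROLLARY 6.1. *For $d\ge2$, the exponent $1/2$ in Corollary 5.1 cannot be lowered, either for $\gamma_0$ or for $c$. For $c$ this remains true when $b=0$ and $\gamma=1$.*

PROOF. The assertion for $\gamma_0$ is Theorem 6.1(i). The time change used in Corollary 5.1 turns that example into one with branching rate one and diffusion matrix $2I/\gamma(\mu)$. □
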